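\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\title[Unique continuation in transversely isotropic media]{Unique continuation theorems for transversely isotropic elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B60; 35J47; 74B05; 74E10}
\keywords{unique continuation; transverse isotropy; Carleman estimates}

\begin{document}

\begin{abstract}
We prove weak unique continuation for the elasticity system in every transversely isotropic medium whose moduli and axis are of class $C^{1,1}$, with no condition on the characteristic roots. We also show that in three dimensions no other anisotropic symmetry class admits such a theorem.
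\end{abstract}

\maketitle

\section{Introduction and results}

A basic question about an elastic body is whether a nontrivial deformation can leave a part of it exactly at rest. Let $\Omega\subset\R^n$, $n\geq3$, be open and connected. A displacement $u$ with strain $e(u)=\frac12(\nabla u+\nabla u^T)$ has the energy
\[
E(u)=\frac12\int_\Omega\langle\CC e(u),e(u)\rangle\,dx,
\]
where the \emph{elasticity tensor} $\CC(x)$ is a self-adjoint map on real symmetric matrices. It is called \emph{strongly convex} if it is positive definite, and \emph{strongly elliptic} if $\langle\CC e,e\rangle>0$ for all nonzero $e=\xi\otimes\eta+\eta\otimes\xi$. The critical points of $E$ solve
\begin{equation}\label{static}
\Div(\CC e(u))=0.
\end{equation}
To include time-harmonic waves we consider, more generally,
\begin{equation}\label{system}
\LL u:=\Div(\CC e(u))+A^i\partial_iu+A^0u=0,
\end{equation}
where $A^0,\dots,A^n$ are locally Lipschitz complex matrices. Such a system has the \emph{unique continuation property} if every solution $u\in H^1_{\rm loc}(\Omega)$ that vanishes on a nonempty open set vanishes identically. This property underlies Runge approximation, uniqueness in scattering and the detection of cracks and cavities. For isotropic media it is classical \cite{DR}.

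\begin{Theorem}[Dehman--Robbiano]\label{lame}
If $\CC$ is smooth, isotropic and strongly convex, then \eqref{static} has the unique continuation property.
\end{Theorem}

For anisotropic media the characteristic roots can be multiple and non-smooth. The uniqueness theorem of Calder\'on \cite{Cal} then does not apply, and an example of Pli\'s \cite{Plis} shows that ellipticity and smoothness of the coefficients alone are not enough.

This article concerns the standard model for layered rocks, fibre-reinforced materials and hexagonal crystals. The tensor $\CC$ is \emph{transversely isotropic} with axis $a$, $|a|=1$, if
\begin{equation}\label{TI}
\begin{aligned}
\langle\CC e,e\rangle={}&(c_{11}-2c_{66})(\tr\Pi e\Pi)^2+2c_{66}|\Pi e\Pi|^2+4c_{44}|\Pi ea|^2\\
&+2c_{13}(\tr\Pi e\Pi)\langle ea,a\rangle+c_{33}\langle ea,a\rangle^2,
\end{aligned}
\end{equation}
where $\Pi=I-a\otimes a$. By a \emph{$C^{1,1}$ transversely isotropic medium} we mean a strongly elliptic tensor field of this form whose axis $a(x)$ and five moduli $c_{ij}(x)$ are locally of class $C^{1,1}$.

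Up to a positive factor, the determinant of the principal symbol is a product of quadratic forms $|\Pi\xi|^2+s\langle a,\xi\rangle^2$. Here $s$ takes the values $c_{44}/c_{66}$ and $s_0\pm\sqrt D$, where
\begin{equation}\label{disc}
s_0=\frac{c_{11}c_{33}+c_{44}^2-(c_{13}+c_{44})^2}{2c_{11}c_{44}},\qquad D=s_0^2-\frac{c_{33}}{c_{11}}.
\end{equation}
For an isotropic tensor all three values equal $1$. Thus even in a smooth and weakly anisotropic medium there may be triple roots, and $D$ may change sign in a complicated way, so that the roots are only H\"older continuous. To our knowledge, unique continuation for general transversely isotropic media has remained open, even for smooth moduli and a constant axis.

We settle this problem in two steps. The first only excludes zeros of $D$.

\begin{Theorem}\label{distinct}
In a $C^{1,1}$ transversely isotropic medium in which $D$ has no zeros, the system \eqref{system} has the unique continuation property.
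\end{Theorem}

Our main result removes this restriction.

\begin{Theorem}\label{main}
In every $C^{1,1}$ transversely isotropic medium, the system \eqref{system} has the unique continuation property.
\end{Theorem}

It yields uniqueness in the Cauchy problem.

\begin{Theorem}\label{cauchy}
Let $\Omega$ be a Lipschitz domain, and let the coefficients of $\LL$ satisfy the hypotheses of Theorem \ref{main} in a neighbourhood of $\overline\Omega$. If $u\in H^1(\Omega)$ solves \eqref{system}, and both $u$ and its traction vanish on a nonempty open part of $\partial\Omega$, then $u=0$.
\end{Theorem}

The continuous symmetry is essential. In a cubic crystal with fixed axes, a smooth variation of the bulk modulus alone can destroy unique continuation. We write $\operatorname{diag}e$ for the diagonal part of $e$.

\begin{Theorem}\label{cubic}
For every sufficiently small $\varepsilon>0$ there are a ball $\Omega\subset\R^3$ centred at $0$ and a smooth function $b\geq1$ on $\Omega$ with the following property. For the strongly convex tensor
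\begin{equation}\label{cubictensor}
\CC e=2e+\varepsilon\operatorname{diag}e+(b-1)(\tr e)I,
\end{equation}
equation \eqref{static} has a smooth real solution $u$ with $0\in\supp u\subset\{x_1\geq x_2\}$.
\end{Theorem}

By \cite{FV}, the symmetry group in $SO(3)$ of an elasticity tensor is conjugate to one of eight groups: the trivial group, $\mathbb Z_2$, the dihedral groups $D_2,D_3,D_4$, the rotation group of the cube, $O(2)$ and $SO(3)$. The results above decide all eight cases.

\begin{Theorem}\label{classes}
Let $G$ be one of these groups. Equation \eqref{static} has the unique continuation property for all smooth, strongly convex, pointwise $G$-invariant tensor fields on domains in $\R^3$ if and only if $G=O(2)$ or $G=SO(3)$.
\end{Theorem}

\begin{Rem}
\begin{enumerate}
\item The isotropic case has been refined in several ways \cite{AITY,Weck,AM,LNUW}, up to strong unique continuation for a Lipschitz shear modulus. Adjoining $\Div u$ as a new unknown is a standard device in these works. We consider only continuation from open sets.
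\item Earlier anisotropic results need additional hypotheses on the symbol; see \cite{NUW} for transversely isotropic media and \cite{NW} for plane elasticity. Honda, Lin, Nakamura and Sasayama \cite{HLNS} point out that the hypotheses of Calder\'on's theorem fail for general transversely isotropic media, and they treat second order systems under further technical assumptions. For plates, the analogous difficulty is excluded by the dichotomy condition of \cite{MRV}. The role of the problem in scattering theory is discussed in \cite{KSS}.
\item Our starting point is the method of Branding and Oniciuc \cite{BO} for biharmonic maps. They adjoin derivatives of the solution as new unknowns until each unknown satisfies a scalar elliptic inequality of second order, and then apply Aronszajn's theorem \cite{Aro}. In our case the scalar operators are complex, differ from one unknown to another, and have only H\"older coefficients. We therefore replace Aronszajn's theorem by a new Carleman estimate.
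\item Regularizing the roots at a scale that depends on the frequency is familiar from weakly hyperbolic equations \cite{CJS}. Weights whose convexity grows with the frequency were used by Tarama \cite{Tar} for real non-Lipschitz coefficients. The new ingredient here is a correction of the weight of the type $|D|\log|D|$. The proof of Theorem \ref{cubic} follows the scheme of Pli\'s \cite{Plis} for gluing waves near a double root, with an extra step that puts all errors into one real coefficient.
\end{enumerate}
\end{Rem}

Repeated indices are summed. Latin indices run from $1$ to $n$ and Greek indices from $1$ to $n-1$. Scalar operators act on each Cartesian component, and $|u|_k=\sum_{j\leq k}|\nabla^ju|$ is a pointwise quantity. Pointwise inequalities are understood almost everywhere.

\section{Proofs of the theorems}

We first find combinations of first derivatives of $u$ that satisfy scalar second order equations. We then prove a Carleman estimate for such equations and apply it to all the unknowns with one weight.

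\subsection{The new unknowns}

Put
\[
\Delta'=\Pi^{ij}\partial_i\partial_j,\qquad\partial_a^2=a^ia^j\partial_i\partial_j,\qquad q_s=\Delta'+s\,\partial_a^2.
\]
With $\gamma=c_{13}+c_{44}$ we define
\[
B_1=\begin{pmatrix}c_{11}&\gamma\\0&c_{44}\end{pmatrix},\qquad
B_2=\begin{pmatrix}c_{44}&0\\\gamma&c_{33}\end{pmatrix},\qquad
S=B_1^{-1}B_2,\qquad s_3=\frac{c_{44}}{c_{66}}.
\]
Strong ellipticity gives $c_{11},c_{33},c_{44},c_{66}>0$. It also gives
\[
\det(yB_1+zB_2)=(c_{11}y+c_{44}z)(c_{44}y+c_{33}z)-\gamma^2yz>0
\]
for $y=|\Pi\xi|^2$, $z=\langle a,\xi\rangle^2$ and $\xi\neq0$, since this is the determinant of the symbol on a plane containing $a$ and $\xi$. Hence $S$ has no eigenvalue in $(-\infty,0]$. Its eigenvalues are $s_0\pm\sqrt D$, and by the Cayley--Hamilton theorem
\begin{equation}\label{CH}
(S-s_0)^2=D\cdot I.
\end{equation}
The new unknowns are
\[
V=\begin{pmatrix}\Pi^{ij}\partial_iu_j\\a^ia^j\partial_iu_j\end{pmatrix},\qquad
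W_s=(S-s)V,\qquad\omega=\Pi(\nabla u-\nabla u^T)\Pi.
\]

\begin{Lem}\label{reduction}
Let $u\in H^3_{\rm loc}$, let $s$ be a complex $C^{1,1}$ function, and put $R(u)=|\LL u|_1+|u|_2$. On compact sets we have
\begin{align}
|q_su|+|q_s\nabla u|&\leq C\big(|\nabla^2W_s|+|\nabla^2\omega|+R(u)\big),\label{red1}\\
|\Delta'V+S\partial_a^2V|+|q_{s_3}\omega|&\leq CR(u).\label{red2}
\end{align}
\end{Lem}

\begin{proof}
Suppose first that all coefficients are constant, that there are no lower order terms, and that $a$ is the last coordinate vector. Then $V_1=\partial_\alpha u_\alpha$, $V_2=\partial_nu_n$, $\omega_{\alpha\beta}=\partial_\beta u_\alpha-\partial_\alpha u_\beta$, and
\begin{align*}
(\LL u)_\alpha&=c_{66}\Delta'u_\alpha+c_{44}\partial_n^2u_\alpha+(c_{11}-c_{66})\partial_\alpha V_1+\gamma\partial_\alpha V_2,\\
(\LL u)_n&=c_{44}\Delta'u_n+c_{33}\partial_nV_2+\gamma\partial_nV_1.
\end{align*}
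Using $\Delta'u_\alpha=\partial_\alpha V_1+\partial_\beta\omega_{\alpha\beta}$ and $B_1W_s=(B_2-sB_1)V$, we find
\begin{equation}\label{id1}
\begin{aligned}
c_{44}\,q_su_\alpha&=\partial_\alpha(B_1W_s)_1+(c_{44}-sc_{66})\partial_\beta\omega_{\alpha\beta}+s(\LL u)_\alpha,\\
c_{44}\,q_su_n&=-\partial_n(B_1W_s)_2+(\LL u)_n.
\end{aligned}
\end{equation}
Differentiating the formulas for $\LL u$ gives
\begin{equation}\label{id2}
B_1\Delta'V+B_2\partial_n^2V=\begin{pmatrix}\partial_\alpha(\LL u)_\alpha\\\partial_n(\LL u)_n\end{pmatrix},\qquad
c_{66}\,q_{s_3}\omega_{\alpha\beta}=\partial_\beta(\LL u)_\alpha-\partial_\alpha(\LL u)_\beta.
\end{equation}

These identities can be written in arbitrary Cartesian coordinates by means of $a$ and $\Pi$. For variable coefficients they remain true up to terms that involve $A^0,\dots,A^n$ or in which a derivative falls on a coefficient. In \eqref{id1} those terms form a first order operator with Lipschitz coefficients applied to $u$. We may therefore differentiate once more, which gives \eqref{red1}. In \eqref{id2} they are bounded by $C|u|_2$, which gives \eqref{red2}.
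\end{proof}

\subsection{A Carleman estimate}\label{secCarleman}

In this subsection $D$ is any real $C^{1,1}$ function near $0\in\R^n$ with $D(0)=0$, possibly the zero function. Let $\psi_0$ be smooth and real, with $\psi_0(0)=0$ and $|\nabla\psi_0(0)|=1$.

We use two large parameters. First $\kappa$ is chosen large, and then $\lambda\geq\lambda_0(\kappa)$. \emph{All constants $C$, including those implicit in $O(\cdot)$, are independent of $\kappa$ and $\lambda$.} On the ball $U=\{|x|<\kappa^{-3}\}$ put
\[
\psi=\psi_0+3\kappa^{-3},\qquad h=e^{\lambda\psi},\qquad\tau=\frac{\lambda h}{\kappa}.
\]
Then $\kappa^{-3}\leq\psi\leq5\kappa^{-3}$. In particular $\log h\leq5\lambda\kappa^{-3}$, while $h$ grows faster than any power of $\lambda$, uniformly on $U$.

With a standard mollifier $\eta$ define $d(x)=\int D(x-y/h(x))\,\eta(y)\,dy$. This function is smooth and
\begin{equation}\label{dbounds}
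|d-D|\leq\frac Ch,\qquad|\nabla d|+|\nabla^2d|\leq C,\qquad|\nabla^3d|\leq Ch,\qquad|\nabla^4d|\leq Ch^2.
\end{equation}
Indeed, the first two derivatives can be taken under the integral, and the derivatives of $1/h$ tend to zero. After the substitution $z=x-y/h(x)$, each further derivative falls on the kernel and costs a factor $Ch$. Next put
\[
\mu=\sqrt{d+i/h},\qquad\rho=|\mu|^2=\sqrt{d^2+h^{-2}},\qquad H=\frac{\kappa h}{\rho}.
\]
Since $d$ is real, the principal square root $\mu$ is smooth. We have
\begin{gather}
|\mu|\leq\frac C\kappa,\qquad\frac1\rho\leq h,\qquad\frac1{\rho^2}\leq\frac H\kappa,\qquad H\leq\kappa h^2\leq\frac{\tau^2}{\lambda},\label{basic}\\
\nabla\mu=\frac{\nabla d}{2\mu}+O(1),\qquad
|\nabla^2\mu|\leq C\Big(h^{1/2}+\frac{|\nabla d|^2}{\rho^{3/2}}\Big)\leq C\Big(h^{1/2}+\frac{H|\nabla d|^2}{\kappa h^{1/2}}\Big).\label{mubounds}
\end{gather}

Let $f''(t)=(1+t^2)^{-1/2}$ with $f(0)=f'(0)=0$, and let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Our weight is
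\[
\Phi=\frac h\kappa+\kappa\,\chi(\lambda d)f(hd).
\]
The second summand changes the gradient very little, but it adds a large positive term to the Hessian near the zeros of $d$.

\begin{Lem}\label{weight}
On $U$ we have $h/(2\kappa)\leq\Phi\leq2h/\kappa$ and
\begin{align*}
\nabla\Phi&=\tau\nabla\psi+O(\tau/\kappa),\\
\nabla^2\Phi&=\lambda\tau\,\nabla\psi\otimes\nabla\psi+H\,\nabla d\otimes\nabla d+O(\lambda\tau/\kappa),\\
\nabla^k\Phi&=H_k\,(\nabla d)^{\otimes k}+O(\tau^{k-1}),\qquad k=3,4,
\end{align*}
with scalar functions $|H_k|\leq CH\rho^{2-k}$.
\end{Lem}

\begin{proof}
Write the second summand of $\Phi$ as $\Theta(x,d(x))$, where $\Theta(x,z)=\kappa\chi(\lambda z)f(h(x)z)$. We have
\[
|f(t)|\leq C|t|\log(2+|t|),\qquad|f'(t)|\leq C\log(2+|t|),\qquad|f^{(l)}(t)|\leq C(1+t^2)^{(1-l)/2}\quad(l\geq2).
\]
These bounds are preserved by $t\partial_t$, so each $x$-derivative of $\Theta$ costs a factor $C\lambda$. On the support of $\Theta$ we have $|z|\leq2/\lambda$ and $\log(2+h|z|)\leq C\lambda\kappa^{-3}$. Where $\chi(\lambda z)\neq1$ we have $|z|\geq1/\lambda$. It follows that at $z=d(x)$, for $j+l\leq4$,
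\[
|\nabla_x^j\partial_z^l\Theta|\leq C\kappa^{-2}h\lambda^{j+l}+
\begin{cases}0,&l\leq1,\\C\lambda^jH\rho^{2-l},&l\geq2,\end{cases}
\qquad\partial_z^2\Theta=H+O(\kappa^{-2}h\lambda^2).
\]
Since $\kappa^{-2}h\lambda=\tau/\kappa$, the claims on $\Phi$, $\nabla\Phi$ and $\nabla^2\Phi$ follow from the chain rule. For $k=3,4$, by \eqref{dbounds} and \eqref{basic} every term of $\nabla^k\Phi$ other than $\partial_z^k\Theta\,(\nabla d)^{\otimes k}$ is $O(\kappa\lambda h^{k-1})$, hence $O(\tau^{k-1})$. Finally, $\partial_z^k\Theta=O(H\rho^{2-k})+O(\tau^{k-1})$.
\end{proof}

From now on $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(U,e^{2\Phi}dx)$. Let $g_0,g_1$ be complex symmetric matrix functions of class $C^{1,1}$ near $0$, independent of $\kappa$ and $\lambda$. Put
\[
g=g_0+\mu g_1,\qquad q=g^{ij}\partial_i\partial_j,\qquad Y=g_0^{ij}(\partial_id)\partial_j,
\]
and define $\EE(v)\geq0$ by
\[
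\EE(v)^2=\lambda\big(\tau^3|v|^2+\tau|\nabla v|^2+\tau^{-1}|\nabla^2v|^2\big)+H|Yv|^2+H^2|\nabla d|^4|v|^2.
\]

\begin{Lem}\label{carleman}
Assume that $g_0(0)=I+(s-1)a\otimes a$ for a real unit vector $a$ and some $s\in\mathbb C\setminus(-\infty,0]$. Assume also that $g_0$ is real or that $D\equiv0$. Then for all $v\in H^2$ with compact support in $U$,
\begin{align}
\|\EE(v)\|^2&\leq C\|qv\|^2,\label{car1}\\
\|\nabla^2v\|^2&\leq C\lambda^{-1}\|\tau^{1/2}qv\|^2.\label{car2}
\end{align}
\end{Lem}

\begin{proof}
Write $\EE=\EE(v)$. We call a function \emph{small} if it is bounded by $C\kappa^{-1/2}\EE^2$. Let
\[
X=g^{ij}(\partial_i\psi)\partial_j,\qquad\tilde Y=g^{ij}(\partial_id)\partial_j,
\]
so that $|\tilde Yv-Yv|\leq C\rho^{1/2}|\nabla v|$. From \eqref{basic}, \eqref{mubounds} and $\lambda/\tau=\kappa/h$ we get $|\nabla g|\leq Ch^{1/2}$ and
\begin{align}
|\nabla g||\nabla v|+|\nabla g|^2|v|+\lambda\tau|v|+H^{1/2}|\tilde Yv-Yv|&\leq C\kappa^{-1}\EE,\label{p1}\\
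|\nabla^2g||v|+|g^{ij}(\partial_i\bar g)\partial_jv|&\leq C\kappa^{-1}(\lambda/\tau)^{1/2}\EE.\label{p2}
\end{align}
For the last term of \eqref{p2}, note that it is at most $C(|\nabla v|+\rho^{-1/2}|Yv|)$ and that $\rho^{-1/2}=\kappa^{-1}(\lambda/\tau)^{1/2}H^{1/2}$. Lemma \ref{weight} also gives $|\nabla^2\Phi||v|\leq C\EE$.

\emph{Step 1: integration by parts.} Subscripts on $\Phi$ denote derivatives. The adjoint of $\partial_k$ is $\delta_k=-\partial_k-2\Phi_k$. We have $\partial_j\delta_k=\delta_k\partial_j-2\Phi_{jk}$, and $F\delta_k=\delta_kF+(\partial_kF)$ for a function $F$. After symmetrization in $(i,j)$ and in $(k,l)$, these rules give the operator identity
\[
\partial_i\partial_j\delta_k\delta_l=\delta_k\delta_l\partial_i\partial_j-8\delta_k\Phi_{il}\partial_j-4\Phi_{ikl}\partial_j-4\delta_k\Phi_{ijl}+8\Phi_{ik}\Phi_{jl}-2\Phi_{ijkl}.
\]
With $v^{kl}=\bar g^{kl}v\in H^2$ we obtain, by density,
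\begin{equation}\label{ibp}
\begin{aligned}
0\leq\|\delta_k\delta_lv^{kl}\|^2={}&(\partial_i\partial_jv^{kl},\partial_k\partial_lv^{ij})-8(\Phi_{il}\partial_jv^{kl},\partial_kv^{ij})\\
&-8\operatorname{Re}(\Phi_{ikl}\partial_jv^{kl},v^{ij})+\big((8\Phi_{ik}\Phi_{jl}-2\Phi_{ijkl})v^{kl},v^{ij}\big).
\end{aligned}
\end{equation}
We examine the four integrands.

The first equals $|qv|^2$ up to small terms. Indeed, the terms with exactly one factor $\nabla^2v$ are small by \eqref{p2} and $|\nabla^2v|\leq(\tau/\lambda)^{1/2}\EE$. Those with no such factor are small by \eqref{p1} and \eqref{p2}.

In the second, the terms containing $\nabla g$ are bounded by $C|\nabla^2\Phi||v|(|\nabla g||\nabla v|+|\nabla g|^2|v|)$, which is small. What remains is $-8\Phi_{il}(g\nabla v)^i\overline{(g\nabla v)^l}$. By Lemma \ref{weight} and \eqref{p1}, it equals $-8\lambda\tau|Xv|^2-8H|Yv|^2$ up to small terms.

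The third is bounded by a constant times
\[
H|\nabla d|^2|v|\,\big(\rho^{-1}|\tilde Yv|+h^{3/2}|v|\big)+\tau^2|v|\big(|\nabla v|+h^{1/2}|v|\big).
\]
This is small, because $\rho^{-1}\leq\kappa^{-1/2}H^{1/2}$ and $h\leq\tau$.

In the fourth, $|\nabla^4\Phi||v|^2\leq C(\kappa^{-1}H^2|\nabla d|^4+\tau^3)|v|^2$ is small. The other part equals $8H^2|\tilde Yd|^2|v|^2$ up to small terms, and $\tilde Yd=Yd+O(|\nabla d|^2/\kappa)$.

Thus \eqref{ibp} gives
\begin{equation}\label{step1}
8\lambda\|\tau^{1/2}Xv\|^2+8\|H^{1/2}Yv\|^2-8\|H(Yd)v\|^2\leq\|qv\|^2+C\kappa^{-1/2}\|\EE\|^2.
\end{equation}

\emph{Step 2: the negative term.} We claim that
\begin{equation}\label{step2}
2\|H(Yd)v\|^2\leq\|H^{1/2}Yv\|^2+C\kappa^{-1/2}\|\EE\|^2.
\end{equation}
If $D\equiv0$, then $d=0$ and there is nothing to prove. Otherwise $Y$ is real, with adjoint $Y^*=-Y-\Div Y-2Y\Phi$. For $w=H^{1/2}v$ this gives
\[
\|Yw\|^2\geq\|Yw\|^2-\|Y^*w\|^2=\big((Y\Div Y+2YY\Phi)w,w\big).
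\]
By \eqref{dbounds} and Lemma \ref{weight},
\[
Y\Div Y+2YY\Phi\geq2H(Yd)^2-C\lambda\tau|\nabla d|^2-C\tau.
\]
The last two terms are small after multiplication by $H|v|^2$. Moreover $|Y\log H|\leq C(\lambda+|\nabla d|^2/\rho)$, so $|Yw-H^{1/2}Yv|\leq C\kappa^{-1/2}\EE$ by \eqref{basic} and \eqref{p1}. This proves \eqref{step2}.

\emph{Step 3: an elliptic estimate.} We claim that
\begin{equation}\label{step3}
\sum_{k=0}^2\|\tau^{3/2-k}\nabla^kv\|^2\leq C\|\tau^{-1/2}qv\|^2+C\|\tau^{1/2}Xv\|^2.
\end{equation}
Let $G$ be the complex bilinear form $g_0(0)$ and let $\nu=\nabla\psi(0)$. Consider $\zeta=\xi+i\sigma\nu\neq0$ with $\xi\in\R^n$ and $\sigma\geq0$. Since $s\notin(-\infty,0]$,
\[
G(\zeta,\zeta)-2i\sigma G(\nu,\zeta)=G(\bar\zeta,\zeta)=|\Pi\zeta|^2+s|\langle a,\zeta\rangle|^2\neq0.
\]
By homogeneity, $|\xi|^2+\sigma^2\leq C|G(\zeta,\zeta)|+C\sigma|G(\nu,\zeta)|$. Plancherel's theorem then gives, in unweighted norms,
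\[
\sum_{k=0}^2\sigma^{2-k}\|\nabla^kw\|_{L^2}\leq C\|G(\nabla-\sigma\nu,\nabla-\sigma\nu)w\|_{L^2}+C\sigma\|G(\nu,\nabla-\sigma\nu)w\|_{L^2}.
\]
Suppose that $\supp v$ has diameter at most $\lambda^{-2}$. Take $w=e^\Phi v$, and let $\sigma$ be a value of $\tau$ on $\supp v$. On this set the quantities
\[
\tau/\sigma-1,\qquad\nabla\Phi/\sigma-\nu,\qquad\nabla^2\Phi/\sigma^2,\qquad\nabla\psi-\nu,\qquad g-G
\]
are all $O(1/\kappa)$. The resulting errors can be absorbed, and \eqref{step3} follows for such $v$. The general case follows by a partition of unity at scale $\lambda^{-2}$ with bounded overlap. Its commutators are absorbed because $\lambda^4/\tau\to0$ uniformly.

\emph{Step 4: conclusion.} By \eqref{step1} and \eqref{step2},
\[
8\lambda\|\tau^{1/2}Xv\|^2+2\|H^{1/2}Yv\|^2+4\|H(Yd)v\|^2\leq\|qv\|^2+C\kappa^{-1/2}\|\EE\|^2.
\]
If $g_0$ is real, it is positive definite on $U$. So in both cases $|\nabla d|^2\leq C\,Yd$. Together with \eqref{step3} and $\lambda\leq\tau$ we get $\|\EE\|^2\leq C\|qv\|^2+C\kappa^{-1/2}\|\EE\|^2$. This proves \eqref{car1} for large $\kappa$.

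For \eqref{car2}, apply \eqref{car1} to $\tau^{1/2}v$. Each derivative of $\tau^{1/2}$ costs a factor $C\lambda$, so
\[
\lambda\sum_{k=0}^2\|\tau^{2-k}\nabla^kv\|^2\leq C\|\tau^{1/2}qv\|^2+C\lambda^4\|\tau^{1/2}|v|_1\|^2.
\]
The last term is absorbed by the left side.
\end{proof}

\subsection{The case of distinct roots}

From here on $D$ is again the function \eqref{disc}. Suppose that $0\in\Omega$, and let $\psi_0$ be as in Section \ref{secCarleman}. Our aim is the estimate
\begin{equation}\label{goal}
\|u\|^2\leq C\big\|\tau^{1/2}|\LL u|_1\big\|^2\qquad\text{for all }u\in H^3\text{ with compact support in }U,
\end{equation}
for one large $\kappa$ and all large $\lambda$.

\begin{Lem}\label{goal1}
If $D(0)\neq0$, then \eqref{goal} holds with the weight $\Phi=h/\kappa$.
\end{Lem}

\begin{proof}
We use Section \ref{secCarleman} with the zero function in place of $D$, and with $g_1=0$. Near $0$ the eigenvalues $s_\pm=s_0\pm\sqrt D$ of $S$ are of class $C^{1,1}$ and avoid $(-\infty,0]$. Hence Lemma \ref{carleman} applies to $q_{s_+}$, $q_{s_-}$ and $q_{s_3}$.

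By \eqref{red2} we have $q_{s_-}V=-(S-s_-)\partial_a^2V+O(R(u))$. Since $(S-s_+)(S-s_-)=0$, it follows that $|q_{s_-}W_{s_+}|\leq CR(u)$.

Let $J=\|\EE(u)\|^2+\|\EE(\nabla u)\|^2$. We apply \eqref{car1} and \eqref{red1} with $s=s_+$, and then \eqref{car2} to $W_{s_+}$ and $\omega$. This gives
\begin{align*}
J&\leq C\big(\|\nabla^2W_{s_+}\|^2+\|\nabla^2\omega\|^2+\|R(u)\|^2\big)\\
&\leq C\lambda^{-1}\|\tau^{1/2}R(u)\|^2\leq C\lambda^{-2}J+C\big\|\tau^{1/2}|\LL u|_1\big\|^2,
\end{align*}
and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distinct}]
By interior regularity for strongly elliptic systems, every solution $u$ belongs to $H^3_{\rm loc}$. Suppose that $\supp u$ is neither empty nor all of $\Omega$. As $\Omega$ is connected, there is an open ball with closure in $\Omega$ on which $u=0$ and whose boundary meets $\supp u$. Take a point of contact as the origin, and write the centre of the ball as $r\nu$ with $|\nu|=1$. Then
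\[
\psi_0(x):=\langle x,\nu\rangle-\frac{|x|^2}r\leq-\frac{|x|^2}{2r}\qquad\text{on }\supp u.
\]

Fix $\kappa$ such that \eqref{goal} holds, and choose $\chi_0\in C_c^\infty(U)$ equal to $1$ near $0$. Then $\LL(\chi_0u)$ is supported in $\{\psi_0\leq-2\delta\}$ for some $0<\delta<\kappa^{-3}$. Put $h_1=e^{\lambda(3\kappa^{-3}-\delta)}$. By Lemma \ref{weight}, we have $\Phi\leq2h_1e^{-\lambda\delta}/\kappa$ on this support and $\Phi\geq h_1/(2\kappa)$ on $\{\psi_0>-\delta\}$. Therefore \eqref{goal} gives
\[
\int_{\{\psi_0>-\delta\}}|\chi_0u|^2\,dx\leq C\lambda e^{5\lambda}\exp\Big(\frac{h_1}\kappa\big(4e^{-\lambda\delta}-1\big)\Big)\int|\LL(\chi_0u)|_1^2\,dx.
\]
Since $h_1$ grows exponentially in $\lambda$, the right side tends to zero. Thus $u=0$ near $0$, which contradicts $0\in\supp u$.
\end{proof}

\subsection{The case of general moduli}

At a zero of $D$ we replace $\sqrt D$ by its regularization $\mu$. The last two terms of $\EE^2$ control the derivatives that fall on $\mu$.

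\begin{Lem}\label{goal2}
If $D(0)=0$, then \eqref{goal} holds with the weight $\Phi$ built from $D$.
\end{Lem}

\begin{proof}
Now $s_0(0)$ is a real eigenvalue of $S$, so it is positive. Lemma \ref{carleman} therefore applies to $q_{s_3}$, to $q_{s_0}$, and to $q_\pm=q_{s_0}\pm\mu\partial_a^2$. Let $Y$ and $\EE$ be those belonging to $g_0=\Pi+s_0a\otimes a$. Put
\[
J=\|\EE(u)\|^2+\|\EE(\nabla u)\|^2,\qquad W_\pm=(S-s_0\mp\mu)V,
\]
so that $2W_{s_0}=W_++W_-$. By \eqref{car1} and \eqref{red1} with $s=s_0$, followed by \eqref{car2} and \eqref{red2},
\begin{equation}\label{chain}
J\leq\frac C\lambda\Big(\|\tau^{1/2}q_-W_+\|^2+\|\tau^{1/2}q_+W_-\|^2+\|\tau^{1/2}R(u)\|^2\Big).
\end{equation}

By \eqref{red2} we have $q_\mp V=-(S-s_0\pm\mu)\partial_a^2V+O(R(u))$. By \eqref{CH} and \eqref{dbounds},
\[
(S-s_0\mp\mu)(S-s_0\pm\mu)=(D-d-i/h)I=O(1/h).
\]
The product rule and \eqref{mubounds} now give
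\[
|q_\mp W_\pm|\leq C\Big(R(u)+\frac{|u|_3}h+\frac{|YV|}{\rho^{1/2}}+\frac{H|\nabla d|^2}{\kappa h^{1/2}}|\nabla u|+h^{1/2}|\nabla u|\Big).
\]
Here $|YV|\leq C(|Y\nabla u|+|\nabla u|)$ and $\rho^{-1/2}\leq h^{1/2}$. We square and multiply by $\tau/\lambda=h/\kappa$, and obtain
\begin{align*}
\frac\tau\lambda|q_\mp W_\pm|^2
&\leq C\Big(\frac\tau\lambda R(u)^2+\frac1{\kappa^2}\frac\lambda\tau|u|_3^2+\frac{H|Y\nabla u|^2}{\kappa^2}+\frac{H^2|\nabla d|^4|\nabla u|^2}{\kappa^3}+\frac{h^2}\kappa|\nabla u|^2\Big)\\
&\leq C\frac\tau\lambda R(u)^2+\frac C{\kappa^2}\big(\EE(u)^2+\EE(\nabla u)^2\big).
\end{align*}
Inserting this in \eqref{chain} yields
\[
J\leq C(\kappa^{-2}+\lambda^{-2})J+C\big\|\tau^{1/2}|\LL u|_1\big\|^2.
\]
As $C$ is independent of $\kappa$ and $\lambda$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The proof of Theorem \ref{distinct} used the hypothesis on $D$ only to obtain \eqref{goal} at the point of contact, with a weight between $h/(2\kappa)$ and $2h/\kappa$. By Lemmas \ref{weight}, \ref{goal1} and \ref{goal2}, such an estimate holds at every point.
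\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
Add to $\Omega$ a small ball centred on the given part of the boundary, and extend $u$ by zero. The two boundary conditions say that the extension is an $H^1$ weak solution. It vanishes on an open set, so Theorem \ref{main} applies.
\end{proof}

\subsection{A remark on the other symmetry classes}

We now prove Theorems \ref{cubic} and \ref{classes}. The notation of this subsection is independent of the previous ones. In $\R^3$ put
\[
M_i=\Delta+\varepsilon\partial_i^2,\qquad M=M_1M_2M_3,\qquad Q=\partial_1^2M_2M_3+\partial_2^2M_1M_3+\partial_3^2M_1M_2.
\]
For a function $\Psi$ let $u=(\partial_1M_2M_3\Psi,\ \partial_2M_1M_3\Psi,\ \partial_3M_1M_2\Psi)$. Then $\Div u=Q\Psi$. For the tensor \eqref{cubictensor}, the $i$-th component of $\Div(\CC e(u))$ is $M_iu_i+\partial_i(b\Div u)$, without summation. Hence
\begin{equation}\label{potential}
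\Div(\CC e(u))=\nabla(M\Psi+b\,Q\Psi).
\end{equation}

We use the orthonormal coordinates $y=((x_1+x_2)/\sqrt2,\,x_3)$ and $t=(x_1-x_2)/\sqrt2$. We regard $M$ and $Q$ also as homogeneous polynomials of degree six in the dual variables. They are even in the variable dual to $t$, and positive on nonzero real vectors. Put $P=M+(2+t)Q$.

\begin{Lem}\label{roots}
Fix a sufficiently small $\varepsilon>0$. There are unit vectors $\theta(T)\in\R^2$ and positive functions $r_0,r_1,r_2$ of $(t,T)$, all smooth near the origin and with $r_0\neq r_2$, such that for $t>T$ the roots of $r\mapsto(M+(2+t)Q)(\theta(T),-ir)$ are
\[
\pm\big(r_0+r_1\sqrt{t-T}\big),\qquad\pm\big(r_0-r_1\sqrt{t-T}\big),\qquad\pm r_2.
\]
Moreover $Q(\theta(0),-ir_0(0,0))\neq0$, and $\theta(0)$ is not a critical point of $\theta\mapsto(Q/M)(\theta,0)$ on the unit circle.
\end{Lem}

\begin{proof}
For a unit vector $\theta$ put $z=\theta_1^2$ and $s=1-r^2$. The squares of the components of $(\theta,-ir)$ in the coordinates $x$ have the elementary symmetric functions
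\[
s,\qquad E_2=\tfrac14(z+r^2)^2+(z-r^2)(1-z),\qquad E_3=\tfrac14(1-z)(z+r^2)^2.
\]
At this vector we therefore have
\[
M=(1+\varepsilon)s^3+\varepsilon^2E_2s+\varepsilon^3E_3,\qquad Q=s^3+2\varepsilon E_2s+3\varepsilon^2E_3.
\]
Substitute $\varepsilon=\eta^3$, $s=\eta^2\sigma$ and $z=\frac13+\eta\xi$. Then $E_2=2\eta\xi+O(\eta^2)$ and $E_3=\frac8{27}+O(\eta)$. Thus
\[
p:=\eta^{-6}(M+bQ)=(1+b)\sigma^3+4b\xi\sigma+\tfrac89b+O(\eta)
\]
is a polynomial in all its variables, cubic in $\sigma$. For $\eta=0$, $b=2$, $\xi=-\frac12$ it equals $3(\sigma-\frac23)^2(\sigma+\frac43)$. At the double root,
\[
p_{\sigma\sigma}=12,\qquad p_\xi=\tfrac{16}3,\qquad p_b=-\tfrac4{27}.
\]
We apply the implicit function theorem to $p=p_\sigma=0$ in the unknowns $(\sigma,\xi)$. For $b=2$ and small $\eta>0$ there is still a real double root, with the same signs of these derivatives, and a different real simple root. Both have $s$ near $0$, hence $r$ near $\pm1$. Also $Q=\eta^6p_b\neq0$ at the double root.

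Fix such an $\eta$ and put $b=2+t$. Near the positive double root, $p$ is a positive multiple of $(r-r_0)^2-\Gamma$. Here $r_0$ and $\Gamma$ are smooth in $(t,z)$, with $\Gamma_t>0$ and $\Gamma_z<0$. Hence $\Gamma=r_1^2(t-T(z))$ with $r_1>0$ and $T'\neq0$, and we take $T$ as the parameter.

Finally, for $r=0$ we have $Q/M=1-\varepsilon+2\varepsilon(z-\frac34z^2)+O(\varepsilon^2)$. Its derivative in $z$ does not vanish near $z=\frac13$.
\end{proof}

For large integers $m$ put
\begin{gather*}
k_m=m^{10},\qquad t_m=m^{-1/2},\qquad\theta_m=\theta(t_{m+2}),\qquad I_m=\{t>0:-\tfrac12\leq t^{-2}-m\leq\tfrac32\},\\
\varrho_m(t)=r_0(t,t_{m+2})-r_1(t,t_{m+2})\sqrt{t-t_{m+2}}.
\end{gather*}
On $I_m$ the difference $t-t_{m+2}$ is comparable to $m^{-3/2}$.

\begin{Lem}\label{waves}
There are positive functions $f_m$ on $I_m$ such that $\Psi_m=f_m(t)\cos(k_m\langle\theta_m,y\rangle)$ solves $P\Psi_m=0$, and
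\[
f_m^{(j)}=k_m^j\big(\varrho_m^j+O(m^{-7})\big)f_m\quad(j\leq6),\qquad|f_m^{(j)}|\leq C_jk_m^jf_m\quad(j\geq0).
\]
\end{Lem}

\begin{proof}
For $F=(k_m^{-j}f_m^{(j)})_{j=0}^5$ the equation reads $F'=k_mA(t)F$. Here $A$ is the companion matrix whose eigenvalues $\ell_1=\varrho_m,\ell_2,\dots,\ell_6$ are the roots in Lemma \ref{roots}. They are real, at least $1/m$ apart, and have derivatives $O(m)$. Each is close to at most one other. So their Vandermonde matrix $N$ satisfies $K:=-N^{-1}N'=O(m^2)$.

We seek $F=cNw$ with a scalar function $c>0$ and $w_1=1$. The equations become
\[
c'=\big(k_m\ell_1+(Kw)_1\big)c,\qquad w_j'=k_m(\ell_j-\ell_1)w_j+(Kw)_j-w_j(Kw)_1\quad(j\geq2).
\]
Impose $w_j=0$ at the left end of $I_m$ if $\ell_j<\ell_1$, and at the right end otherwise. Since $k_m|\ell_j-\ell_1|\geq m^9$, variation of constants defines a contraction on $\{\sup|w_j|\leq1\}$. Its fixed point satisfies $w_j=O(m^{-7})$ for $j\geq2$. This proves the asymptotic formula for the derivatives of order at most five. The remaining claims follow from the differential equation and its derivatives.
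\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
\emph{Gluing the waves.} On $I_{m-1}\cap I_m$ we have $\varrho_{m-1}-\varrho_m\geq cm^{-3/4}$ with $c>0$, whereas $k_m/k_{m-1}=1+O(1/m)$. Hence, for large $m$,
\begin{equation}\label{ratio}
\big(\log(f_{m-1}/f_m)\big)'\geq m^9\qquad\text{on }I_{m-1}\cap I_m.
\end{equation}
Starting from a large $m_0$, normalize the waves by $f_m(t_m)=f_{m-1}(t_m)$. Each $f_m$ is increasing, and $f_m(t_{m+1})\leq e^{-m^8}f_m(t_m)$. Together with \eqref{ratio} this gives $f_m=O(e^{-m^7})$ on $I_m$.

Choose $\chi\in C_c^\infty(-\frac13,\frac43)$ equal to $1$ on $[-\frac14,\frac54]$, and put
\[
\tilde\Psi=\sum_{m\geq m_0}\chi(t^{-2}-m)\Psi_m\quad(0<t<t_{m_0}),\qquad\tilde\Psi=0\quad(t\leq0).
\]
This function is smooth. The error $P\tilde\Psi$ vanishes outside the layers $\frac14\leq\pm(t^{-2}-m)\leq\frac13$.

\emph{Removing the error.} We would like to divide the error by $Q\tilde\Psi$, so we must first make it vanish on the zero set of $Q\tilde\Psi$. Consider one of the larger, pairwise disjoint layers
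\[
\Lambda=\{\tfrac18\leq\pm(t^{-2}-m)\leq\tfrac38\}.
\]
Call a function on such a layer \emph{negligible} if each of its derivatives, including the function itself, is $O(m^{-l})$ for every $l$. By \eqref{ratio}, one wave $f(t)\cos(k\langle\theta,y\rangle)$ dominates the other on $\Lambda$, their amplitudes differing by a factor of at least $e^{m^7}$. The cutoff of the dominant wave equals $1$ there.

Rotate $y$ to coordinates $(z_1,z_2)$ with $z_1=\langle\theta,y\rangle$, and work in $|z_1|,|z_2|\leq2$. By Lemmas \ref{roots} and \ref{waves}, the function $P\tilde\Psi/f$ is negligible and
\begin{equation}\label{nodal}
Q\tilde\Psi=k^6f\,\big(\beta(t)\cos kz_1+\text{negligible}\big).
\end{equation}
Here $\beta$ is bounded away from zero, and its derivatives are bounded by powers of $m$. So the zero set of $Q\tilde\Psi$ consists of graphs $\{\phi=0\}$, where
\[
\phi=z_1-(j+\tfrac12)\pi/k-\phi_0(z_2,t),\qquad j\in\mathbb Z,
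\]
and $\phi_0$ is negligible, uniformly in $j$.

For each graph that meets $|z_1|\leq\frac32$, we add to $\tilde\Psi$ the function
\[
Z=f(t)\,\chi_1(k\phi)\big(\phi^5v_5(z_2,t)+\phi^6v_6(z_2,t)\big),
\]
where $\chi_1\in C_c^\infty(-1,1)$ equals $1$ near $0$. These functions have disjoint supports. We choose $v_5$ and $v_6$ such that
\begin{equation}\label{match}
QZ=0,\qquad MZ=-P\tilde\Psi\qquad\text{on }\{\phi=0\}.
\end{equation}
Let $B$ be $M$ or $Q$. Write $B_0=B(\theta,0)$, and let $B_0'$ be the derivative of the polynomial $B$ at $(\theta,0)$ in the $z_2$-direction. Its derivative there in the $t$-direction vanishes by evenness. Since $\nabla\phi-(\theta,0)$ is negligible, on $\{\phi=0\}$ we get
\[
\frac{BZ}{120f}=6B_0v_6+B_0'\,\partial_{z_2}v_5+\dots,
\]
where the dots are linear in $v_6,v_5,\nabla v_5$ with negligible coefficients.

The first equation of \eqref{match} thus expresses $v_6$ in terms of $v_5$ and $\nabla v_5$. By Lemma \ref{roots}, $M_0'-M_0Q_0'/Q_0$ is bounded away from zero. So the second equation takes the form
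\[
\partial_{z_2}v_5+\alpha_1\partial_tv_5+\alpha_2v_5=\alpha_3
\]
with negligible $\alpha_1,\alpha_2,\alpha_3$, where $\alpha_3$ is supported in the smaller layer. We solve it along characteristics with $v_5=0$ on $z_2=0$. Along a characteristic, $t$ changes by a negligible amount. Hence $v_5$ and $v_6$ are negligible and vanish near the two planes bounding $\Lambda$.

Let $\Psi$ be the function obtained by making all these corrections in all layers, for $|y|<1$. It is smooth and still satisfies \eqref{nodal}. By \eqref{match}, $Q\Psi$ vanishes in $\Lambda$ exactly on the same graphs, and these zeros are simple. Again by \eqref{match}, the negligible function $P\Psi/f$ vanishes on them. Near a graph, $Q\Psi/(k^7f\phi)$ is bounded away from zero and its derivatives are bounded by powers of $m$. It follows that
\[
\tilde b=-\frac{P\Psi}{Q\Psi}
\]
is smooth and negligible on $\Lambda$, and vanishes near the planes bounding $\Lambda$.

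Extend $\tilde b$ by zero outside the layers. Being negligible, it is smooth across $t=0$. Then $b=2+t+\tilde b$ satisfies $M\Psi+bQ\Psi=0$, and $b\geq1$ in a small ball around $0$. By \eqref{potential}, $u$ solves \eqref{static}. It vanishes for $t\leq0$. By \eqref{nodal}, $\Div u=Q\Psi$ is nonzero at $y=0$ in every layer, so $0\in\supp u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}]
A smooth tensor field invariant under $O(2)$ or $SO(3)$ has the form \eqref{TI} with a constant axis and smooth moduli. Strong convexity implies strong ellipticity, so Theorem \ref{main} applies. Each of the other six groups is conjugate to a subgroup of the rotation group of the cube. After a rotation, the tensor of Theorem \ref{cubic} is therefore $G$-invariant, and unique continuation fails for it.
\end{proof}

\end{document}
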